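# Conjugacy and factor maps of minimal flows of arbitrary countable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every countably infinite group $G$ we determine the Borel complexity of pointed and unpointed conjugacy of free minimal $G$-flows, on the Cantor space and on arbitrary compact metrizable spaces. We also show that the factor relation on Cantor minimal flows is a complete analytic quasi-order. For $G=\mathbb Z$, conjugacy and flip conjugacy are Borel complete already on a family of uniquely ergodic, zero-entropy systems that are all measure-theoretically isomorphic and strongly orbit equivalent.

## 1. Introduction

Throughout, $G$ is a countably infinite group. A *flow* is an action of $G$ by homeomorphisms on a nonempty compact metrizable space. A *$G$-map* is a continuous equivariant map. Two minimal flows are *weakly conjugate* if each is a factor of the other.

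Let $Q$ be the Hilbert cube. We write $=^+$ for the relation "having the same range" on $\mathbb R^{\mathbb N}$. We write $E_{tt}$ for the relation "converging along the same subsequences" on $Q^{\mathbb N}$.

### Previous results

For $G=\mathbb Z$ the following is known.

* Kaya [K1] proved that pointed conjugacy of Cantor minimal systems is Borel bireducible with $=^+$, and that $=^+$ reduces to unpointed conjugacy.
* Deka, García-Ramos, Kasprzak, Kunde and Kwietniak [DGKKK] proved that conjugacy and flip conjugacy of these systems are complete analytic as sets of pairs.
* Li and Peng [LP] proved that neither pointed nor unpointed conjugacy of compact minimal systems is classifiable by countable structures.
* Dai, Deng, Shi, Wu and Yang proved that conjugacy of Cantor minimal systems is Borel complete, that is, bireducible with isomorphism of countable graphs [D1]. They also proved that conjugacy of compact minimal systems is bireducible with the universal orbit equivalence relation of Polish group actions [D2].

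For general $G$, conjugacy of free minimal subshifts is not smooth [GJS2], and pointed conjugacy of minimal flows is Borel [K2].

### Results

Graphs have vertex set $\mathbb N$. An embedding is an isomorphism onto an induced subgraph.

**Theorem A.** For every countably infinite group $G$ there is a Borel map $\Gamma\mapsto X_\Gamma$ from graphs to free minimal Cantor $G$-flows such that
$$X_\Gamma\cong X_\Delta\iff \Gamma\cong\Delta,\qquad X_\Delta\text{ is a factor of }X_\Gamma\iff \Delta\text{ embeds in }\Gamma .$$

**Theorem B.** For every countably infinite group $G$, the following hold for free minimal $G$-flows.

1. Conjugacy of Cantor flows is Borel complete.
2. Every analytic quasi-order Borel reduces to the factor relation on Cantor flows. Hence every analytic equivalence relation Borel reduces to weak conjugacy.
3. Conjugacy of compact metrizable flows is bireducible with the universal orbit equivalence relation.
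4. Pointed conjugacy is bireducible with $=^+$ for Cantor flows, and with $E_{tt}$ for compact metrizable flows.

**Theorem C.** For $G=\mathbb Z$, the systems in Theorem A can be chosen so that:

1. they are uniquely ergodic, have zero entropy, and are all measure-theoretically isomorphic;
2. no $X_\Gamma$ is conjugate to the inverse of any $X_\Delta$;
3. the systems $X_\Gamma$ for which $\Gamma$ embeds every finite graph are all strongly orbit equivalent.

Consequently, conjugacy and flip conjugacy are Borel complete, and the factor relation is a complete analytic quasi-order, within a single strong orbit equivalence class and a single measure-theoretic isomorphism class.

For $G=\mathbb Z$, statements B(1), B(3) and the first half of B(4) are the theorems of [D1], [D2] and [K1]. The second half of B(4) is then close to results in [LP, DKPS], and I claim no priority for that case. To my knowledge, Theorem A, Theorem B(2) and Theorem C are new even for $\mathbb Z$, and Theorem B is new for general groups. The conjugacy problem for minimal subshifts is not addressed here.

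### Method

From [D2] I take the idea of blowing up fibres of an extension by a product of finite symmetric groups, and of obtaining conjugacies from asymptotic matchings. The main new step is a rigidity lemma (Lemma 3), which controls all factor maps between the blow-ups, for any acting group. It reduces the theorems to counting arguments.

We use the following published results.

* Every $G$ has a free, hence a free minimal, subshift in $2^G$ [GJS1].
* Isomorphism of connected graphs is Borel complete [FS]. Embeddability of connected graphs is a complete analytic quasi-order [LR].
* Homeomorphism of compact subsets of $Q$ is bireducible with the universal orbit equivalence relation [Z]. So is isomorphism of compact metrizable spaces equipped with countably many closed relations [RZ].
* A group is not a finite union of cosets of subgroups of infinite index [N].
* The Lovász local lemma [EL]: finitely many events of probability at most $p$, each independent of the family of all but $d\geq1$ of the others, can be avoided simultaneously if $4pd\le1$.

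## 2. Conventions and blow-ups

The shift on $A^G$ is $(gz)(h)=z(hg)$. For a function $f$ on a flow, put $f^*(x)=(f(gx))_{g\in G}$.

Compact flows are coded as closed invariant subsets of $Q^G$. Cantor flows are coded as homomorphisms $G\to\operatorname{Homeo}(2^{\mathbb N})$. A perfect subset of a fixed Cantor space can be identified with $2^{\mathbb N}$ in a Borel way, using the splitting nodes of its tree.

Let $S$ be a free minimal Cantor flow, $W$ a minimal flow, and $\rho:W\to S$ a $G$-map. We use the letter $\rho$ for every natural projection to $S$. Let $s\in S$, and let $f$ be a continuous map from $W\setminus\rho^{-1}(s)$ to a compact metrizable space. Put $W^\circ=\rho^{-1}(S\setminus Gs)$ and define the *blow-up*
$$W[f]=\overline{\{(w,f^*(w)):w\in W^\circ\}},\qquad \bar f(w,c)=c(e).$$

If $(w,c)\in W[f]$, then $c(g)=f(gw)$ unless $g\rho(w)=s$. So $W[f]\to W$ is one-to-one over $W^\circ$, and we regard $W^\circ$ as a dense subset of $W[f]$. Every subflow of $W[f]$ projects onto $W$ and therefore contains $W^\circ$. Hence $W[f]$ is minimal. It is free because it extends $S$.

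The translates of $\rho^{-1}(s)$ are pairwise disjoint, so they are null for every invariant probability measure. Thus $W[f]\to W$ induces a bijection of invariant probability measures and is an isomorphism for each of them.

## 3. A flow with many symmetries

For $n\ge2$ let $\Omega_n=\{0,\dots,n-1\}^n$, viewed as a set of words. Put
$$\Omega=\bigsqcup_{n\ge2}\Omega_n,\qquad L=\prod_{n\ge2}\operatorname{Sym}(\Omega_n),\qquad L_i=\prod_{2\le n\le i+2}\operatorname{Sym}(\Omega_n).$$
The compact group $L$ acts on $\Omega$. Each $L_i$ is both a subgroup and a quotient of $L$. We let $L$ act on $S\times L^G$ by multiplying every $L$-coordinate on the left. This action commutes with $G$.

For minimal flows with a prescribed compact group of automorphisms, see [GTWZ]. We need the following more specific statement.

**Lemma 1.** There are a free minimal subshift $S\subseteq2^G$, a point $s_0\in S$, and a minimal $L$-invariant subflow $Y\subseteq S\times L^G$ whose fibre over $s_0$ is a single $L$-orbit. If $G=\mathbb Z$, then $Y$ can be taken uniquely ergodic with zero entropy.

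*Proof.* Take any free minimal subshift $S$ and any $s_0\in S$. We construct finite sets $F_i\nearrow G$, clopen sets $U_i\searrow\{s_0\}$, and patterns $w_i\in L^{F_i}$, each extending the previous one. Start with $F_0=\{e\}$, $U_0=S$ and $w_0(e)=1$.

Put $R_i=\{g:gs_0\in U_i\}$, an infinite set. Call the sets $F_ig$ with $g\in R_i$ the *$i$-blocks*. A pattern $z$ has *multiplier* $\ell$ on this block if $z(ag)=\ell w_i(a)$ for all $a\in F_i$. We maintain three conditions.

1. The sets $F_ig$, $g\in R_i$, are pairwise disjoint.
2. If $j<i$, $g\in R_i$, $hg\in R_j$, and $F_jh$ meets $F_i$, then $h\in R_j$ and $F_jh\subseteq F_i$.
3. The pattern $w_i$ has a multiplier on every block of level at most $i$ contained in $F_i$.

Suppose stage $i$ is complete. By (1) and (2), the maximal blocks among those of level at most $i$ partition $G$. Let $F_{i+1}$ be a finite union of them that contains $F_i$, the first $i$ elements of $G$, and at least $|L_i|$ blocks of level $i$.

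Define $w_{i+1}$ by assigning a multiplier to each of these maximal blocks. Assign $1$ to $F_i$, and use every element of $L_i$ on some $i$-block. Conditions (2) and (3) at earlier levels give (3) at level $i+1$.

Choose a clopen neighbourhood $U_{i+1}\subseteq U_i$ of $s_0$, of diameter less than $2^{-i}$, so small that:

* the sets $aU_{i+1}$, $a\in F_{i+1}$, are pairwise disjoint;
* for $h\in F_{i+1}^{-1}F_{i+1}$ and $j\le i$, the set $hU_{i+1}$ is contained in $U_j$ or disjoint from it.

These give (1) and (2) at level $i+1$.

Let $y_0=(s_0,\bigcup_iw_i)$, and let $Y$ be its orbit closure. By (3), every $(s,z)\in Y$ with $s\in U_i$ satisfies $z|_{F_i}\in Lw_i$. So the fibre over $s_0$ is contained in $Ly_0$.

Every orbit in $Y$ contains a point $(s,z)$ with $s\in U_{i+1}$, say with $z|_{F_{i+1}}=\lambda w_{i+1}$. For each $\ell\in L_i$, some translate $(s',z')$ of this point has $s'\in U_i$ and $z'|_{F_i}=\lambda\ell w_i$. The set $\lambda L_i$ projects onto $L_i$. Letting $i\to\infty$, we see that every orbit closure in $Y$ contains $Ly_0$. Thus $Y$ is minimal and $L$-invariant.

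*The case $G=\mathbb Z$.* Here we use generalized Morse sequences in the style of Keane. Let $w_0$ be the one-letter word $1$, and let $w_{i+1}$ be the concatenation of the words $\ell w_i$, $\ell\in L_i$. Put $q_i=|w_i|$, and let $\mathbb O=\varprojlim\mathbb Z/q_i$ be the odometer.

Let $Y'$ consist of the pairs $(o,z)\in\mathbb O\times L^{\mathbb Z}$ such that $z[a,a+q_i)\in Lw_i$ whenever $o+a\equiv0\pmod{q_i}$. This is an $L$-invariant flow. Over $o\notin\mathbb Z$ its fibre is a single $L$-orbit, because the aligned blocks containing $0$ exhaust $\mathbb Z$.

Suppose $f$ depends only on $o\bmod q_k$ and on the projections to $L_k$ of $z(-k),\dots,z(k)$. For $i\ge k$, the projection of any word $\lambda w_{i+1}$ to $L_k$ consists of the $|L_k|$ left multiples of the projection of $w_i$, each used equally often. So the average of $f$ along any aligned $(i+1)$-block is $a_i+O(1/q_i)$, with $a_i$ independent of the block. Hence all invariant measures agree on $f$, and $Y'$ is uniquely ergodic. There are at most $q_i|L_k|^2$ projected words of length $q_i$, so $Y'$ has zero entropy.

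For $o\neq0$, let $\chi(o)$ be the parity of the largest $i$ with $o\equiv0\pmod {q_i}$. Put $S=\mathbb O[\chi]$. If $o\ne o'$, a suitable integer $a$ with $o+a$ close to $0$ gives $\chi(o+a)\ne\chi(o'+a)$. So $S$ embeds in $2^{\mathbb Z}$.

The fibre product $S\times_{\mathbb O}Y'\subseteq S\times L^{\mathbb Z}$ differs from $Y'$ only over $\mathbb Z\subseteq\mathbb O$. It is therefore uniquely ergodic with zero entropy. Let $Y$ be its unique minimal subflow, which is $L$-invariant by uniqueness. Take $s_0$ over any point of $\mathbb O\setminus\mathbb Z$. ∎

## 4. Rigidity

Call $s\in S$ *solitary* if no other point of $S$ differs from $s$ in only finitely many coordinates.

**Lemma 2.** The solitary points of a minimal subshift $S\subseteq2^G$ form a comeager set.

*Proof.* Let $D\subseteq G$ be finite and nonempty. The points that remain in $S$ when all their coordinates in $D$ are flipped form a closed set. It suffices to show that this set has empty interior.

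Suppose instead that it contains a nonempty cylinder $U$ of $S$, supported on a finite set $D'\supseteq D$. Fix $s\in S$. Choose a maximal $I\subseteq\{g:gs\in U\}$ such that the sets $D'g$, $g\in I$, are disjoint. Independently for each $g\in I$, flip $s$ on $Dg$ with probability $1/2$. Every outcome lies in $S$.

Fix $d\in D$. The symbols at the sites of $dI$ are independent fair bits. By minimality of $S$ and maximality of $I$, we have $G=CdI$ for some finite $C$. Take $F_0\subseteq G$ of size $k$, and put $F=C^{-1}F_0$. Every translate $Fh$ contains at least $k/|C|$ points of $dI$.

The event that the pattern $s|_F$ appears on $Fh$ thus has probability at most $2^{-k/|C|}$. It shares random bits with at most $|D|^2|F|^2=O(k^2)$ other such events. For large $k$, the local lemma and compactness give a point of $S$ in which $s|_F$ never appears. This contradicts minimality. ∎

Below, $\varepsilon=1$ is allowed for every $G$, and $\varepsilon=-1$ is allowed only for $G=\mathbb Z$. An *$\varepsilon$-map* is a continuous map $\pi$ satisfying $\pi(gx)=g^\varepsilon\pi(x)$.

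**Lemma 3.** Let $S\subseteq2^G$ be a free minimal subshift and $s_1\in S$ a solitary point. Let $\rho:W\to S$ be a $G$-map from a zero-dimensional minimal flow. There is a continuous $m:S\setminus\{s_1\}\to\{0,1\}$ with the following property. If $\pi:W[m\rho]\to S[m]$ is an $\varepsilon$-map, then $\varepsilon=1$ and there is a finite $C\subseteq G$ such that
$$\rho\pi(x)\in C\rho(x)\quad\text{for all }x.$$

*Proof.* A *code* is a triple $(\varepsilon,E,\Phi)$, where $E\subseteq G$ is finite and $\Phi:W\times2^E\to2\times2$ is continuous. There are countably many codes; enumerate them. Fix finite symmetric sets $E_n\nearrow G$ such that $E_n$ contains $e$ and the sets $E$ of the first $n$ codes.

**Construction.** We choose clopen sets $N_n\searrow\{s_1\}$, elements $h_n\in G$, and pairwise disjoint clopen sets $V_n\subseteq N_n\setminus\{s_1\}$. The function $m$ will be the indicator of $\bigcup_nV_n$.

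At stage $n$, let $m_n$ be the indicator of $\bigcup_{j<n}V_j$. It is continuous on $S$ and vanishes at $s_1$. Put $S_n=\{(s,m_n^*(s)):s\in S\}$. For each code define $\Phi_n:W\to(2\times2)^G$ by
$$\Phi_n(w)(g)=\Phi\big(g^\varepsilon w,\ (m_n(ag^\varepsilon\rho(w)))_{a\in E}\big).$$
Both $\Phi_n(W)$ and $S_n$ are minimal subshifts, so they are equal or disjoint. Choose the following finite subsets of $G$, which depend on $n$.

* Sets $H_1,H_2,H_3$, with the $E_nH_i$ pairwise disjoint, such that for each of the first $n$ codes with $\Phi_n(W)\neq S_n$, these two subshifts have no common restriction to any $H_i$. Compactness gives one such set, and we take suitable right translates of it.
* A set $D_1$ such that $m_n(s)=0$ whenever $s\in S$ agrees with $s_1$ on $D_1$. Put $D_2=E_n^2D_1$.
* A symmetric set $D_3\supseteq D_2\cup H_1\cup H_2\cup H_3$ such that every $s\in S$ agreeing with $s_1$ on $D_3\setminus D_2$ also agrees with it on $D_2$. This exists by compactness, since $s_1$ is solitary.

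Choose a clopen neighbourhood $N_n\subseteq N_{n-1}$ of $s_1$, of diameter less than $1/n$, so small that:

(a) its points agree with $s_1$ on $D_3$;

(b) for each $s\in S$, at most one $g\in E_nD_3$ satisfies $gs\in N_n$;

(c) it misses the finite set $J_{n-1}\not\ni s_1$ defined at the previous stage.

Here $N_0=S$ and $J_0=\varnothing$. Condition (b) is possible by freeness. By (a), $m_n$ vanishes on $N_n$.

Next choose $h_n\notin E_n^2$ with $h_ns_1\in N_n$ such that
$$h_nkh_n^{-1}\notin E_n\quad\text{for every }k\in E_n\text{ with infinite conjugacy class.}\tag{1}$$
The excluded elements form finitely many left cosets of subgroups of infinite index. Finitely many left translates of $\{h:hs_1\in N_n\}$ cover $G$. So $h_n$ exists by Neumann's lemma.

Put $J_n=E_n\{h_n,h_n^{-1}\}E_ns_1$, which does not contain $s_1$. Choose a clopen $V_n\subseteq N_n\setminus\{s_1\}$ with $V_n\cap J_n=\{h_ns_1\}$. This completes the construction. The resulting $m$ is continuous off $s_1$.

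**Verification.** On both $W[m\rho]$ and $S[m]$, write $\bar m$ for the added coordinate at $e$. In either flow put
$$O_n=\{x:\bar m(x)\ne m_n(\rho(x))\}=\{x:\rho(x)\in N_n,\ \bar m(x)=1\}.$$
Note that $\rho(O_n)\subseteq V_n\cup N_{n+1}$.

Let $\pi$ be an $\varepsilon$-map. Since $x\mapsto\pi(x)(e)$ is locally constant, there is a code such that, for $x$ lying over $w\in W$,
$$\pi(x)(g)=\Phi\big(g^\varepsilon w,\ (\bar m(ag^\varepsilon x))_{a\in E}\big).$$
Let $n$ be at least the index of this code. Call $g$ *bad for $x$* if $Eg^\varepsilon\rho(x)$ meets $N_n$. If $g$ is not bad, then $\pi(x)(g)=\Phi_n(w)(g)$. By (b),
$$g,g'\in D_3\text{ both bad for }x\ \Longrightarrow\ g'\in E_n^2g.\tag{2}$$

*Step 1: $\Phi_n(W)=S_n$.* Fix $x$. By (2), at most one $H_i$ contains a bad element. By (b), at most one $H_i$ contains an element $g$ with $g\rho\pi(x)\in N_n$. On a remaining $H_i$, the point $\pi(x)$ agrees both with $\Phi_n(w)$ and with a point of $S_n$. The choice of the $H_i$ gives the claim.

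*Step 2: if $\pi(x)\in O_n$, then $ax\in O_n$ for some $a\in E$.* By Step 1, $\Phi_n(w)=(s,m_n^*(s))$ for some $s\in S$. By (a), $s$ agrees with $s_1$ at every element of $D_3$ that is not bad.

If $D_1$ has no bad element, then $s$ agrees with $s_1$ on $D_1$. Otherwise (2) shows that all bad elements of $D_3$ lie in $D_2$, and the choice of $D_3$ again makes $s$ agree with $s_1$ on $D_1$.

In both cases $m_n(s)=0$, whereas $\bar m(\pi(x))=1$. So $\Phi_n(w)(e)\ne\pi(x)(e)$. The arguments of $\Phi$ must therefore differ, which means that $ax\in O_n$ for some $a\in E$.

*Step 3.* The sets $V_n$ accumulate at $s_1$, so some $y\in S[m]$ has $\rho(y)=s_1$ and $\bar m(y)=1$. By minimality $\pi$ is onto; choose $x$ with $\pi(x)=y$. Step 2 applies for all large $n$, so $\rho(x)=ks_1$ for some $k\in E^{-1}$.

We also have $\pi(h_n^\varepsilon x)=h_ny\in O_n$. By Step 2 and (c), there is $a_n\in E$ with
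$$a_nh_n^\varepsilon ks_1\in J_n\cap(V_n\cup N_{n+1})=\{h_ns_1\}.$$
By freeness, $a_nh_n^\varepsilon k=h_n$.

If $\varepsilon=-1$, then $G=\mathbb Z$ and $h_n^2\in Ek$ for all large $n$. This is impossible because $h_n\to\infty$. So $\varepsilon=1$ and $h_nkh_n^{-1}=a_n^{-1}\in E_n$. By (1), the conjugacy class $C$ of $k^{-1}$ is finite.

The set $\{x':\rho\pi(x')\in C\rho(x')\}$ is closed and invariant, and it contains $x$. It is therefore the whole flow. ∎

## 5. Reduction to combinatorics

Fix $S,s_0,Y$ from Lemma 1. Partition $S\setminus\{s_0\}$ into nonempty clopen sets $A_n$, $n\ge2$, converging to $s_0$. Define a locally constant map $p:Y\setminus\rho^{-1}(s_0)\to\Omega$ by
$$p(s,z)=z(e)(0^n)\in\Omega_n\qquad(s\in A_n).$$
Then $p(\ell y)=\ell p(y)$ for $\ell\in L$.

Let $u_\infty:\Omega\to2^{\mathbb N^{<\mathbb N}}$ send a word to its set of prefixes. By Lemma 2, choose a solitary $s_1\notin Gs_0$. Apply Lemma 3 to $W=Y[u_\infty p]$ to obtain $m$, and put
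$$Z=Y[m\rho].$$
The map $p$ and the action of $L$ pass to $Z$. The fibre $Z_0$ of $Z$ over $s_0$ is still a single $L$-orbit. Put $Z^\circ=Z\setminus GZ_0$.

For any map $u$ from $\Omega$ to a compact metrizable space, define
$$X_u=Z[up].$$
This is a free minimal flow. It is a Cantor flow when the target of $u$ is zero-dimensional. The two blow-ups can be performed in either order, since both results are the orbit closure of the same point. In particular $X_{u_\infty}=W[m\rho]$.

Fix $y_*\in Z^\circ$ and let $x_u\in X_u$ be its unique lift. The point $x_u$ depends continuously on $u\in Q^\Omega$, and $X_u$ is its orbit closure. So $u\mapsto(X_u,x_u)$ is Borel.

Write $\omega_i\to\infty$ if the lengths of the words $\omega_i\in\Omega$ tend to infinity. We use three further pieces of notation.

* $\partial u$ is the compact set of all limits of sequences $u(\omega_i)$ with $\omega_i\to\infty$.
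* $u\succeq v$ means that $v(\omega_i)$ converges whenever $\omega_i\to\infty$ and $u(\omega_i)$ converges.
* $u\sim v$ means that $u\succeq v$ and $v\succeq u$.

Interleaving sequences gives two elementary facts.

**(F1)** If $u\sim v$, then $\partial(u,v)$ is the graph of a homeomorphism $\partial u\to\partial v$.

**(F2)** Suppose $u=(1_{B_i})_i$ for countably many sets $B_i\subseteq\Omega$. Then $u\succeq1_B$ if and only if $B$ belongs to the Boolean algebra generated by the $B_i$ and the finite sets.

For the nontrivial direction of (F2), the limit sets of $u$ along $B$ and along its complement are disjoint and compact. A clopen set separating them pulls back to $B$, up to a finite set.

**Lemma 4.** The fibre of $X_u\to Z$ over each point of $Z_0$ is identified with $\partial u$ by the coordinate at $e$. An element $\ell\in L$, acting on $Z$, lifts to a $G$-map $X_u\to X_v$ if and only if $u\succeq v\ell$. It lifts to a conjugacy if and only if $u\sim v\ell$.

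*Proof.* Let $y\in Z_0$, and let $\omega_i\in\Omega_{n_i}$ with $n_i\to\infty$. We claim that there are $y_i\in Z^\circ$ with $y_i\to y$ and $p(y_i)=\omega_i$.

Start with any $y_i\in Z^\circ$ over $A_{n_i}$. These points approach $Z_0=Ly$. Using an $L$-invariant metric, move them by elements of $L$ so that they converge to $y$. Then move $y_i$ by an element of the factor $\operatorname{Sym}(\Omega_{n_i})$ to make $p(y_i)=\omega_i$. These last elements tend to the identity, which proves the claim.

Conversely, if $y_i\in Z^\circ$ and $y_i\to y\in Z_0$, then $p(y_i)\to\infty$. Such a sequence converges in $X_u$ exactly when $up(y_i)$ converges. Together with the claim, this identifies the fibres.

The element $\ell$ lifts exactly when the function $v\ell p$ on $Z^\circ$ extends continuously to $X_u$. This happens exactly when $v\ell p(y_i)$ converges for every sequence $y_i\in Z^\circ$ converging in $X_u$. The condition is automatic for limits not over $Z_0$. By the preceding paragraphs, for limits over $Z_0$ it says that $u\succeq v\ell$.

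Lifts are unique because $Z^\circ$ is dense. Applying the criterion to $\ell$ and $\ell^{-1}$ gives the last assertion. ∎

Call $u$ *admissible* if $u_\infty\succeq u$ or if $\partial u$ is connected.

**Proposition 5.** For all $u$ and $v$, we have $(X_u,x_u)\cong(X_v,x_v)$ if and only if $u\sim v$. If $u$ is admissible, then moreover:

1. $X_v$ is a factor of $X_u$ if and only if $u\succeq v\ell$ for some $\ell\in L$;
2. $X_u\cong X_v$ if and only if $u\sim v\ell$ for some $\ell\in L$;
3. for $G=\mathbb Z$, there is no $(-1)$-map $X_u\to X_v$.

*Proof.* By minimality, a $G$-map sends $x_u$ to $x_v$ exactly when it lifts the identity of $Z$. So Lemma 4 gives the first assertion, and also the "if" parts of (1) and (2).

Let $u$ be admissible and let $\pi:X_u\to X_v$ be an $\varepsilon$-map. Compose it with the projection $X_v\to S[m]$. If $u_\infty\succeq u$, the composite pulls back to $X_{u_\infty}$ by Lemma 4. If $\partial u$ is connected, then $X_u\to Z$ has connected fibres. Since $S[m]$ is zero-dimensional, the composite then descends to $Z$, and again pulls back to $X_{u_\infty}$.

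In either case Lemma 3 gives $\varepsilon=1$, proving (3). It also gives a function $c:X_u\to G$ with finite range such that $\rho\pi(x)=c(x)\rho(x)$.

By freeness $c$ is unique. Its level sets are closed, so it is continuous, and $c(gx)=gc(x)g^{-1}$. Hence $\theta(x)=c(x)x$ is an automorphism of $X_u$, with inverse $x\mapsto c(x)^{-1}x$. The map $\pi'=\pi\theta^{-1}$ satisfies $\rho\pi'=\rho$.

Take $x\in X_u$ over $s_0$. The projections of $x$ and $\pi'(x)$ to $Z$ both lie in $Z_0$, so they differ by some $\ell\in L$. By minimality, $\pi'$ lifts $\ell$. It is a conjugacy if $\pi$ is. Now apply Lemma 4. ∎

## 6. Graphs

We combine the tree of tuples of [FS] with growth rates that record types.

Fix $\beta:\mathbb N\to\mathbb N$ taking every value infinitely often. A node $t=(t_1,\dots,t_k)$ of the tree $\mathbb N^{<\mathbb N}$ *names* the tuple $(\beta t_1,\dots,\beta t_k)$. The *type* of a tuple in a graph consists of its length and its pattern of equalities and adjacencies. Number all types by $0,1,2,\dots$ in order of nondecreasing length. Let $r_\Gamma(t)$, the *label* of $t$, be the number of the type in $\Gamma$ of the tuple named by $t$. Labels strictly increase along branches.

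Define words $c_\Gamma(t)$ of length $r_\Gamma(t)$ by
$$c_\Gamma(\varnothing)=\varnothing,\qquad c_\Gamma(tj)=c_\Gamma(t)\,j\,0\cdots0 .$$
Let $B_t^\Gamma\subseteq\Omega$ be the set of words with prefix $c_\Gamma(t)$. For $B\subseteq\Omega$, write $|B|_n=|B\cap\Omega_n|$. The sets $B^\Gamma_{tj}$, $j\in\mathbb N$, are pairwise disjoint subsets of $B^\Gamma_t$, and
$$|B_t^\Gamma|_n=n^{\,n-r_\Gamma(t)}\quad\text{for all large }n.\tag{3}$$

Put $u_\Gamma=(1_{B_t^\Gamma})_t$ and $X_\Gamma=X_{u_\Gamma}$. These depend on $\Gamma$ in a Borel way, and $u_\infty\succeq u_\Gamma$. Let $\mathcal B_\Gamma$ be the Boolean algebra generated by the sets $B_t^\Gamma$ and the finite sets. By (F2) and Proposition 5, Theorem A follows from the next lemma.

**Lemma 6.** The graph $\Delta$ embeds in $\Gamma$ if and only if $\ell\mathcal B_\Delta\subseteq\mathcal B_\Gamma$ for some $\ell\in L$. The graphs are isomorphic if and only if $\ell\mathcal B_\Delta=\mathcal B_\Gamma$ for some $\ell\in L$.

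*Proof.* For a finite subtree $T$ containing the root, the sets
$$P_t=B_t\setminus\bigcup_{tj\in T}B_{tj}\qquad(t\in T)$$
partition $\Omega$. By (3), $|P_t|_n=(1+o(1))n^{n-r(t)}$.

*From graphs to algebras.* Let $f:\Delta\to\Gamma$ be an embedding. Choose an injection $\tilde f:\mathbb N\to\mathbb N$ with $\beta\tilde f=f\beta$, bijective if $f$ is. Applied coordinatewise, it gives a label-preserving tree embedding $t\mapsto t'$.

For each finite subtree $T$, corresponding pieces of the partitions for $T$ and $T'$ have equal size in $\Omega_n$ for large $n$, by (3). So some permutation of $\Omega_n$ carries $B^\Delta_t\cap\Omega_n$ to $B^\Gamma_{t'}\cap\Omega_n$ for all $t\in T$.

Let $T$ exhaust the tree sufficiently slowly as $n$ grows. We obtain $\ell\in L$ such that $\ell B_t^\Delta$ and $B_{t'}^\Gamma$ differ by a finite set for every $t$. Thus $\ell\mathcal B_\Delta\subseteq\mathcal B_\Gamma$, with equality if $f$ is onto.

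*From algebras to graphs.* For $B\in\mathcal B_\Gamma$ define
$$\widehat B=\{t: B^\Gamma_{tj}\setminus B\text{ is finite for all but finitely many }j\}.$$
Up to a finite set, $B=\bigcup_{t\in J}P_t$ for some finite subtree $T$ and some $J\subseteq T$. Then $\widehat B$ is the set of nodes whose longest prefix in $T$ belongs to $J$. This gives three facts.

(i) The map $B\mapsto\widehat B$ is a Boolean homomorphism.

(ii) All but finitely many nodes of $\widehat B$ have their parent in $\widehat B$.

(iii) If $|B|_n=(1+o(1))n^{n-r}$, then $\widehat B$ has exactly one node $v$ with label $r$, and $|B\mathbin\triangle B_v^\Gamma|_n=o(n^{n-r})$.

For (iii), the growth assumption says that the least label in $J$ is $r$ and that it occurs exactly once. Nodes of $\widehat B\setminus J$ have larger labels.

Suppose $\ell\mathcal B_\Delta\subseteq\mathcal B_\Gamma$. For each node $t$, let $t'$ be the node given by (iii) for $B=\ell B^\Delta_t$. The tuples named by $t$ in $\Delta$ and by $t'$ in $\Gamma$ have the same type. We claim that
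$$(tj)'\text{ is a child of }t'\text{ for all but finitely many }j.\tag{4}$$
By (i), the nodes $(tj)'$ are distinct elements of $\widehat B$. By (ii), all but finitely many have their parent in $\widehat B$. That parent has label $r_\Delta(t)$, since the type of a tuple determines the types of its initial segments. By (iii), it equals $t'$. This proves (4).

Every vertex has infinitely many names. So (4) lets us choose a branch naming $0,1,2,\dots$ whose image is also a branch. Since types are preserved, the image branch defines an embedding of $\Delta$ in $\Gamma$.

Now suppose $\ell\mathcal B_\Delta=\mathcal B_\Gamma$. Distinct nodes with the same label give disjoint sets. Hence $t'$ is characterized by
$$r_\Gamma(t')=r_\Delta(t),\qquad |\ell B_t^\Delta\mathbin\triangle B_{t'}^\Gamma|_n=o(n^{n-r_\Delta(t)}).$$
This condition is symmetric. So $t\mapsto t'$ is a bijection whose inverse is the map obtained from $\ell^{-1}$, and (4) holds in both directions. Each pair $(t,t')$ can therefore be extended to another such pair naming any prescribed vertex on either side. Back-and-forth gives $\Delta\cong\Gamma$. ∎

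This proves **Theorem A**.

Conjugacy of Cantor flows is isomorphism of their countable clopen algebras equipped with the $G$-action, so it reduces to graph isomorphism. Together with Theorem A, this proves **B(1)**. Theorem A and [LR] give **B(2)**.

## 7. Compact flows and pointed flows

### Proof of B(3)

For the upper bound, regard a flow as a compact space equipped with the graphs of the maps $g\in G$, and apply [RZ].

For the lower bound, choose in a Borel way a dense sequence $d_1,d_2,\dots$ in each nonempty compact $K\subseteq Q$. Let
$$\operatorname{Cone}(K)=\{(\tau,\tau k):0\le\tau\le1,\ k\in K\}.$$
Its apex is $0$. Its *base* $\{\tau=1\}$ is a copy of $K$.

A nonzero word $\omega\in\Omega_n$ has *parameters* $(i,j)$ if it begins with exactly $j$ zeros followed by the letter $i\neq0$. There are $n^{n-j-1}$ such words. For them put
$$u_K(\omega)=\Big(\frac jn,\ \frac jn\,d_i\Big),$$
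and put $u_K(0^n)=0$. Then $\partial u_K=\operatorname{Cone}(K)$ is connected, so $u_K$ is admissible. By Proposition 5 and [Z], it suffices to prove that
$$K\text{ is homeomorphic to }K'\iff u_K\sim u_{K'}\ell\text{ for some }\ell\in L .$$

($\Rightarrow$) A homeomorphism $K'\to K$ extends to the cones. So $u_{K'}\sim v$, where $v$ is defined like $u_K$ from another dense sequence $(d_i')$ in $K$. The Hausdorff distance $\delta_n$ between $\{d_i:i<n\}$ and $\{d'_i:i<n\}$ tends to $0$.

Take two copies of $\Omega_n$, one carrying $u_K$ and the other $v$. From each word with parameters $(i,j)$, $j\ge1$, draw an arrow to a word in the other copy with parameters $(i',j-1)$, where the points of $K$ indexed by $i$ and $i'$ are within $\delta_n$.

The arrows can be given distinct heads. Indeed, each copy has only $(n-1)n^{n-j-1}$ words with second parameter $j$, while each single pair $(i',j-1)$ offers $n^{n-j}$ targets.

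Since $j$ decreases along arrows, they form disjoint paths, each ending at a word whose value is the apex. Along each path, match the first word with the second, the third with the fourth, and so on. All unmatched words have value $0$, and the two copies contain equally many of them. Match these arbitrarily.

The resulting permutations form an element $\ell\in L$ for which the distance between $u_K(\omega)$ and $v(\ell\omega)$ tends to $0$ as $\omega\to\infty$. Hence $u_K\sim v\ell\sim u_{K'}\ell$.

($\Leftarrow$) Let $H:\operatorname{Cone}(K)\to\operatorname{Cone}(K')$ be the homeomorphism given by (F1). A point $\xi$ lies in the base of $\operatorname{Cone}(K)$ if and only if

> for every $\delta>0$, some neighbourhood $O$ of $\xi$ satisfies $|u_K^{-1}(O)|_n\le n^{\delta n}$ for all large $n$.

For a point of the base, take $O=\{\tau>1-\delta\}$. If $\xi$ has first coordinate $\tau<1$, then the preimage of any neighbourhood eventually contains at least $n^{(1-\tau)n-1}$ words of $\Omega_n$, by taking $j=\lfloor\tau n\rfloor$.

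Let $O'$ be an open neighbourhood of $H(\xi)$, and let $O$ be a closed neighbourhood of $\xi$ with $H(O)\subseteq O'$. By compactness, $\ell u_K^{-1}(O)\setminus u_{K'}^{-1}(O')$ is finite. The same holds with $K$ and $K'$ exchanged. Since $\ell$ preserves each $\Omega_n$, the map $H$ preserves the displayed condition in both directions. Thus it maps base onto base. ∎

### Proof of B(4)

For a sequence $a=(a_n)$ in $Q$, let $u_a$ take the value $a_n$ on $\Omega_n$. Then $u_a\sim u_b$ exactly when $a\,E_{tt}\,b$. By Proposition 5, $E_{tt}$ reduces to pointed conjugacy.

Conversely, let $(g_n)$ list every element of $G$ infinitely often. Send $(X,x)$ to the sequence $(g_nx)_n$ in $Q^G\cong Q$. Conjugate pointed flows give equivalent sequences. As in (F1), equivalent sequences give a homeomorphism sending $gx$ to $gx'$ for every $g$, and this is a pointed conjugacy.

For Cantor flows, the upper bound is Kaya's argument. The map $U\mapsto\{g:gx\in U\}$ embeds the clopen algebra equivariantly in $\mathcal P(G)$. By Stone duality its countable range is a complete invariant of $(X,x)$.

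For the lower bound, fix a Borel family $(I_r)_{r\in\mathbb R}$ of infinite, pairwise almost disjoint subsets of $\mathbb N$. Send $(r_k)_k$ to $u_a$, where $a_n=(1_{I_{r_k}}(n))_k$.

The Boolean algebra generated by the sets $I_{r_k}$ and the finite sets contains $I_r$ only if $r$ is one of the $r_k$. Otherwise $I_r$ would almost equal the complement of a finite union of sets $I_{r_k}$, leaving no room for the remaining members of the family. By (F2) and Proposition 5, this reduces $=^+$ to pointed conjugacy of Cantor flows. ∎

## 8. Proof of Theorem C

Let $G=\mathbb Z$ and use the uniquely ergodic, zero-entropy $Y$ of Lemma 1. By Section 2, $Z$ and every $X_\Gamma$ are uniquely ergodic and measure-theoretically isomorphic to $Y$. They have zero entropy by the variational principle. This proves (1). Statement (2) follows from Proposition 5(3).

For (3), recall the group
$$K^0(X)=C(X,\mathbb Z)/\{f-f\circ T\}$$
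of a Cantor minimal system $(X,T)$. If the system is uniquely ergodic, a nonzero class is positive exactly when its integral is positive [HPS]. Two Cantor minimal systems are strongly orbit equivalent exactly when their ordered groups are isomorphic by a map preserving the class of $1$ [GPS]. So it suffices to find a group isomorphism that preserves $[1]$ and integrals.

Let $\chi_t$ be the coordinate functions on $\partial u_\Gamma$, with $\chi_\varnothing=1$. They separate points, and each product of two of them is one of the two or zero. So they span $C(\partial u_\Gamma,\mathbb Z)$. They are linearly independent because all the sets $P_t$ in Lemma 6 are infinite. Denote also by $\chi_t$ the continuous extension of $1_{B_t^\Gamma}\circ p$ to $X_\Gamma$.

Choose functions $\varphi_k\in C(Z,\mathbb Z)$ whose restrictions form a basis of the free abelian group $C(Z_0,\mathbb Z)$. For $t\ne\varnothing$, put $f^\Gamma_{k,t}=\varphi_k\chi_t$. We claim that
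$$C(X_\Gamma,\mathbb Z)=C(Z,\mathbb Z)\oplus\bigoplus_{k,\ t\neq\varnothing,\ j\in\mathbb Z}\mathbb Z\,(f^\Gamma_{k,t}\circ T^j).\tag{5}$$

A locally constant function on $X_\Gamma$ is constant on the fibres of $X_\Gamma\to Z$, except over finitely many translates of $Z_0$. It belongs to $C(Z,\mathbb Z)$ exactly when there are no exceptions.

By Lemma 4, the preimage of $Z_0$ is $Z_0\times\partial u_\Gamma$. So subtracting a unique integer combination of the $f^\Gamma_{k,t}$ makes the function constant on the fibres over $Z_0$. The subtracted function is constant on every other fibre. Treating each translate of $Z_0$ in this way proves (5). It follows that
$$K^0(X_\Gamma)=K^0(Z)\oplus\bigoplus_{k,\ t\ne\varnothing}\mathbb Z[f^\Gamma_{k,t}].$$

Suppose $\Gamma$ and $\Delta$ both embed every finite graph. Then every nonzero label occurs infinitely often in both trees. Choose a bijection $t\mapsto t'$ of the nonroot nodes with $r_\Gamma(t)=r_\Delta(t')$; it need not respect the tree structure. With $\mu$ the invariant measure on $Z$,
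$$\int f^\Gamma_{k,t}-\int f^\Delta_{k,t'}=\sum_n\int_{\rho^{-1}(A_n)}\varphi_k\cdot\big((1_{B^\Gamma_t}-1_{B^\Delta_{t'}})\circ p\big)\,d\mu .$$

The measure $\mu$ is $L$-invariant by uniqueness. For large $n$, the function $\varphi_k$ is $\operatorname{Sym}(\Omega_n)$-invariant and $|B_t^\Gamma|_n=|B_{t'}^\Delta|_n$. So all but finitely many terms vanish. The sum therefore equals $\int\psi_{k,t}\,d\mu$ for some $\psi_{k,t}\in C(Z,\mathbb Z)$.

The identity on $K^0(Z)$, extended by
$$[f^\Gamma_{k,t}]\mapsto[f^\Delta_{k,t'}]+[\psi_{k,t}],$$
is an isomorphism preserving $[1]$ and integrals. This proves (3).

Finally, for a connected graph $\Gamma$ on $\mathbb N$, let $\Gamma^+$ be its disjoint union with one copy of every finite graph. The only infinite component of $\Gamma^+$ is $\Gamma$. So $\Gamma\mapsto\Gamma^+$ preserves and reflects both isomorphism and embeddability. The family $X_{\Gamma^+}$ gives the lower bounds in the last assertion of Theorem C. Flip conjugacy is induced by the non-Archimedean Polish group $\operatorname{Homeo}(2^{\mathbb N})\times\mathbb Z/2$, so it also reduces to graph isomorphism. ∎
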